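# Automorphisms and epimorphisms of free groups with rational constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is decidable, in free groups of every finite rank, whether the automorphic orbit of a word meets a given finitely generated subgroup or rational subset. More generally, it is PSPACE-complete to decide whether a finitely presented group has an epimorphism onto a free group satisfying given rational constraints. We also prove that automorphic orbits, written as reduced words, are effectively EDT0L languages. Consequently, potential positivity, orbit blocking and translation equivalence are decidable in every rank.

## 1. Introduction

Let $F$ be the free group on a finite nonempty set $A$, and write $\operatorname{red} g$ for the reduced word representing $g\in F$. A subset of $F$ is *rational* if it is represented by the language of a finite automaton over $A^{\pm1}$. Finitely generated subgroups and submonoids are examples.

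### Previous results

Whitehead [28] showed how to decide whether two words lie in the same orbit of $\operatorname{Aut}F$, and Gersten [13] did the same for two subgroups. Problem F39 of [2] is the mixed question: can one decide whether a subgroup $H$ contains an automorphic image of a word $u$?

Silva and Weil [26] solved it in rank two, even for rational subsets; see also [8]. In higher rank they treated cyclic subgroups, free factors and "almost bounded" automorphisms. Clifford and Goldstein [7] solved it in every rank when $u$ is primitive. The rank-two argument for rational subsets expresses "being a basis" by equations. It then applies Makanin's theorem [21], as extended to rational constraints by Diekert, Gutiérrez and Hagenah [9]. This fails in higher rank, where primitivity is not even first-order definable [16].

Several related questions had likewise been settled only in rank two.

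- Potential positivity is decidable in rank two [14, 20, 26]. No algorithm was known in higher rank [10].
- Translation equivalence and primitivity blocking are decidable in rank two. Both are listed as open in higher rank in Shpilrain's survey [25].
- Primitive elements and bases form EDT0L languages in rank two. Ciobanu, Elder and Ferov [6], who proved this, asked whether they are EDT0L, or even indexed, in higher rank.

Without constraints, the existence of an epimorphism from a finitely presented group onto $F$ is decidable by Razborov [24]. Elder, Shen and Weiß [11, Open question 5.1] ask for complexity bounds for the corresponding rank problem.

### New results

**Theorem A.** *The following problem is PSPACE-complete.*

*Input: a finite presentation of a group $G$, words $u_1,\dots,u_m$ in its generators, a finite set $A$, and rational subsets $L_1,\dots,L_m$ of $F=F(A)$, given by nondeterministic automata.*

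*Question: is there a surjective homomorphism $\varphi:G\to F$ with $\varphi(u_i)\in L_i$ for all $i$?*

*It is PSPACE-hard already when $G=F$ has rank three and $m=1$.*

Finitely generated free groups are Hopfian, so for $G=F$ this is a question about automorphisms. Theorem A also contains the solvability of equations with rational constraints [9, 21]: present $G$ by the equations and require $\varphi(a)=a$ for the constants. Our proof does not use that result.

A language is *EDT0L* if it has the form $\{h(w_0):h\in\mathcal H\}$, where $w_0$ is a word over a finite alphabet and $\mathcal H$ is a rational set of endomorphisms of the free monoid on that alphabet [1].

**Theorem B.** *For $u_1,\dots,u_m\in F$ and rational $L_1,\dots,L_m\subseteq F$, the language*
$$\{\operatorname{red}\varphi(u_1)\,\#\cdots\#\operatorname{red}\varphi(u_m)\;:\;\varphi\in\operatorname{Aut}F,\ \varphi(u_i)\in L_i\text{ for all }i\}$$
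*is EDT0L, and a description of it is computable. In particular, primitive elements and bases form EDT0L languages in every rank.*

**Corollary C.** *The following questions are decidable, uniformly in the rank. Questions 1–4 are in PSPACE.*

1. *Given $u\in F$ and finitely generated $H,K\le F$, does some automorphism send $u$ into $H$ (Problem F39)? Does some automorphism send $K$ into $H$?*
2. *Is $u$ potentially positive, that is, automorphic to a positive word (Problem F34a)?*
3. *Is $v$ orbit-blocking for $u$, that is, a factor of no cyclically reduced automorphic image of $u$?*
4. *Does a given finitely presented group map onto a free group of given rank?*
5. *Are $u$ and $v$ translation equivalent, that is, do $\varphi(u)$ and $\varphi(v)$ have equal cyclic length for all $\varphi\in\operatorname{Aut}F$ (Problem F38a)?*

### Method and credit

We factor an epimorphism into elementary epimorphisms between presentations of bounded size, in such a way that the images of the $u_i$ are produced without cancellation. Surjectivity is then automatic, and a finite automaton can track the constraints. Sections 2 and 3 suffice for the algorithms concerning automorphisms. Section 4 treats general $G$.

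The proof adapts several known ideas:

- Stallings folds [27];
- systems of isometries on a finite tree [12];
- free collapses and the complexity count of the Makanin–Rips process [4];
- Plandowski's use of contexts of decreasing radius [22];
- the exponent of periodicity [18];
- the compression argument of Plandowski and Rytter [23];
- the description of solution sets by automata of substitutions [5].

## 2. Derivations and diagrams

### 2.1. Moves

Graphs are finite and connected, with a base vertex $o$. Paths are edge paths, possibly empty, and we never cancel in them implicitly. A *map* of graphs sends vertices to vertices and edges to paths, respecting $o$, endpoints and inversion. It acts on paths by substitution.

A *presentation* $P=(X,\mathcal R)$ is a graph with a finite list of *relations* $(\alpha,\beta)$. The two *sides* $\alpha,\beta$ are paths with the same initial vertex and the same terminal vertex. We do not distinguish $(\alpha,\beta)$ from $(\beta,\alpha)$ or $(\alpha^{-1},\beta^{-1})$. Let $\pi(P)$ be the fundamental group of $X$ with a disc attached along each $\alpha\beta^{-1}$. The *size* of $P$ is its number of edges plus $\sum_{\mathcal R}(1+|\alpha|+|\beta|)$.

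There are three moves.

- **Substitution.** Apply a map $X\to X'$ that is surjective on fundamental groups, and replace the relations by their images.
- **Pinch.** Given paths $\alpha,\beta$ with the same initial vertex, identify their terminal vertices and add the relation $(\alpha,\beta)$.
- **Deletion.** Remove a relation $(\alpha,\beta)$, provided that $\alpha\beta^{-1}$ becomes null-homotopic in $X$ after some non-overlapping subpaths, each a side of a remaining relation, are replaced by the opposite sides.

Each move has an associated map of graphs, which induces an epimorphism $\pi(P)\to\pi(P')$. This is clear except for a pinch of distinct vertices. Such a pinch is a homotopy equivalence of 2-complexes: add an edge between the two vertices together with a disc, then contract that edge.

A *derivation* is a finite sequence of moves, and its map is the composite of their maps. Its *width* is the maximum of the sizes of its presentations and of the lengths of edge images under its individual moves.

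### 2.2. Encoding the problem

Let $G=\langle Y\mid\mathcal W\rangle$. Let $S\subset F(Y)$ consist of all suffixes, including $1$, of the generators, the relators and the $u_i$, taken as reduced words. Put
$$N=|S|,\qquad S_y=\{s\in S:ys\in S\}\quad(y\in Y).$$
The set $S$ spans a subtree of the Cayley graph of $F(Y)$ for left multiplication, so $\sum_y|S_y|=N-1$.

Let $P_0$ have one vertex and a loop $t_s$ for each $s\in S$. Its relations are $(t_yt_s,t_{ys})$ for $s\in S_y$, and $(t_r,\text{empty path})$ for $r\in\mathcal W$. Then $t_s\mapsto s$ identifies $\pi(P_0)$ with $G$. Let $P_A$ be the rose with petals $A$ and no relations. Since moves induce epimorphisms, we have:

**Lemma 1.** *If $h$ is the map of a derivation from $P_0$ to $P_A$, there is an epimorphism $\varphi:G\to F$ such that the word $h(t_s)$ represents $\varphi(s)$ for every $s\in S$.*

By Benois' construction [3], which takes polynomial time, we may assume that the $i$th automaton accepts exactly the reduced words representing elements of $L_i$. Call a derivation from $P_0$ to $P_A$ *successful* if that automaton accepts $h(t_{u_i})$ for each $i$.

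Let $\nu$ be the total number of states of these automata. For a word $w$, let $\mu_A(w)$ be its $\nu\times\nu$ Boolean transition matrix in their disjoint union. Define a transition system as follows.

- A *state* is a pair $(P,\mu)$, where $\mu$ assigns a $\nu\times\nu$ Boolean matrix to each oriented edge of $P$ and is extended multiplicatively to paths.
- A move $h:P\to P'$ gives a transition $(P,\mu'\circ h)\to(P',\mu')$.
- The initial states are the $(P_0,\mu)$ such that each $\mu(t_{u_i})$ joins an initial to an accepting state of the $i$th automaton.
- The final state is $(P_A,\mu_A)$.

Successful derivations correspond exactly to paths from an initial state to the final state. For a given bound on the width, the system is finite and computable, once edge and vertex names are taken from a fixed alphabet. It remains to bound the width.

### 2.3. Diagrams

A *diagram* $D=(\Gamma,\mathcal B)$ is a presentation whose oriented edges are labelled by letters of $A^{\pm1}$, compatibly with inversion, such that:

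- **(D1)** every vertex other than $o$ has two outgoing edges with different labels;
- **(D2)** the two sides of each relation carry the same nonempty reduced word;
- **(D3)** every element of $F$ is represented by the label of a loop at $o$.

Its relations are called *bands*, and their sides *bases*. The two edges in the same position on the two sides of a band form a *link* of that band.

A vertex is *natural* if it is $o$, an end of a band, or of valence at least three. By (D1), all other vertices have valence two. Erasing them and forgetting the labels gives a presentation $\widehat D$, the *shape* of $D$. A path with reduced label between natural vertices does not backtrack, so it can be regarded as a path in $\widehat D$.

Suppose that $\pi_1\Gamma$ has rank $r$ and that there are $b$ bands. Only $o$ can have valence one, so at most $2r-1$ vertices have valence at least three. Hence
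$$\widehat D\text{ has at most }3r+2b\text{ edges.}\tag{1}$$

We use three operations on diagrams.

- **Zip** the link $(e,e')$ of a band $(\alpha_1e\alpha_2,\beta_1e'\beta_2)$. This means identifying $e$ with $e'$, together with their corresponding endpoints, and replacing the band by $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$. Empty bands are omitted.
- **Slide:** replace bands $(\alpha,\beta),(\alpha,\gamma)$ by $(\alpha,\beta),(\beta,\gamma)$.
- **Fold:** identify two distinct edges with the same initial vertex and label.

Each operation has a label-preserving quotient map $q$, and preserves (D1)–(D3). A fold does not raise the rank. A zip raises it by at most one, and does not raise it if the link is first or last in its band. If the link is the only one in its band and $e\ne e'$, the rank drops by one.

**Lemma 2.** *For each operation $D\to D'$ there is a derivation $\widehat D\to\widehat{D'}$ with $O(1)$ moves, edge images of length $O(1)$, and width $O(\operatorname{size}\widehat D)$. Its map sends each loop $\gamma$ at $o$ with reduced label exactly to $q(\gamma)$.*

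*Proof.* For a zip, subdivide $\widehat D$ to restore the at most four endpoints of $e,e'$. Pinch $(\alpha_1,\beta_1)$, identify $e$ with $e'$ if they are distinct, and pinch $(\alpha_2,\beta_2)$. The subdivision and the identification are substitutions. Delete the old relation and any empty ones.

For a fold, just subdivide and identify. For a slide, pinch $(\beta,\gamma)$ and delete $(\alpha,\gamma)$.

In each case the result is a subdivision of $\widehat{D'}$. If an edge $x$ of $\widehat{D'}$ is subdivided as $e_1\cdots e_j$, send $e_1$ to $x$ and the other $e_i$ to empty paths. This is a substitution. It acts as required on all non-backtracking paths between natural vertices, including the bases. ∎

**Lemma 3.** *A diagram of rank $r$ without bands has a derivation from its shape to $P_A$ of width $O(r)$. Its map sends each loop at $o$ with reduced label to that label.*

*Proof.* Fold as long as possible. By (D3), the folded graph has a loop edge at $o$ for every $a\in A$, so it is the rose. Apply (1) and Lemma 2. ∎

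### 2.4. The diagram of an epimorphism

Let $\varphi:G\to F$ be onto. In the Cayley tree of $F$, let $K$ be the subtree spanned by $\varphi(S)$, and let $K_y$ be the subtree spanned by $\varphi(S_y)$. Then $1\in K_y$ and $\varphi(y)K_y\subseteq K$.

Cut $K_y$ at its branch points and at the points of $\varphi(S_y)$. This gives at most $2|S_y|$ arcs $J$, which we orient away from $1$.

Form $D_\varphi$ from $K$ by identifying $\varphi(S)$ to one vertex $o$, and then pinching all the pairs $(J,\varphi(y)J)$. For each $y$, take the arcs in order of distance from $1$. The two paths then have the same initial vertex when their turn comes.

This is a diagram. Condition (D1) holds because the leaves of $K$ lie in $\varphi(S)$. Condition (D2) holds because left translation preserves labels, and (D3) because $\varphi$ is onto. Moreover,
$$b\le2N,\qquad r-b\le N.\tag{2}$$

**Lemma 4.** *There is a derivation $P_0\to\widehat D_\varphi$ of width $O(N^2)$ sending each $t_s$ to a loop labelled $\operatorname{red}\varphi(s)$.*

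*Proof.* Retain as vertices of $K$ only its branch points, the points of $\varphi(S)$, and the ends of the arcs $J$ and $\varphi(y)J$. There are $O(N)$ of them. Send $t_s$ to the image of $[1,\varphi(s)]$ in $K/\varphi(S)$. These loops generate the fundamental group, so this is a substitution. Then perform the pinches above.

For $s\in S_y$, the path $[1,\varphi(s)]$ is a concatenation of arcs $J$ of $K_y$. Replacing each by $\varphi(y)J$ turns the image of $t_yt_st_{ys}^{-1}$ into the image of the closed path
$$[1,\varphi(y)]\,[\varphi(y),\varphi(ys)]\,[\varphi(ys),1]$$
of the tree $K$. So this relation can be deleted. The relations coming from $\mathcal W$ have become empty, and are deleted too. Throughout there are $O(N)$ relations, each of length $O(N)$. ∎

## 3. Automorphisms

**Proposition 5.** *Let $G=F$, with $Y=A$ and no relators. For every $\varphi\in\operatorname{Aut}F$ there is a derivation from $P_0$ to $P_A$ of width $O(N^2)$ whose map satisfies $h(t_s)=\operatorname{red}\varphi(s)$ for all $s\in S$. The implied constant is absolute.*

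*Proof.* The *link graph* of a diagram has a vertex for each unoriented edge of the diagram, and an edge for each link. We remove all bands from $D_\varphi$ while maintaining two properties.

1. The edges of the diagram correspond bijectively to a set of surviving edges of $K$, and each base is an arc of $K$ made of surviving edges.
2. The link graph is a forest.

Initially there is one link, joining $e$ to $\varphi(y)e$, for each pair $(y,e)$ with $e$ an edge of $K_y$. A cycle in the link graph would give a nonempty reduced word $g$ such that $\varphi(g)$ stabilizes an edge of the Cayley tree. This is impossible because $\varphi$ is injective. So both properties hold initially.

Call an edge *free* if it lies in exactly one base. When we zip the link $(e,e')$ at a free edge $e$, we regard $e$ as removed and $e'$ as surviving. Other bands are unchanged, and the link graph loses a leaf. Both properties persist.

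Partition the list of bases into *blocks*, using the equivalence relation generated by sharing an edge. Put
$$\tau=\sum_{\text{blocks }B}\max(0,|B|-2).$$
Initially $\tau\le2b\le4N$. Splitting a block or removing bases from it never increases $\tau$. As long as bands remain, perform the first applicable step below.

**(a) Some base has a free first or last edge.** Zip its link. Bases only shrink or disappear, so neither $b$ nor $\tau$ increases.

**(b) Some block consists of two bases occupying the same arc $\alpha$.** These belong to different bands. Indeed, a band $(\alpha,\alpha)$ would give loops in the link graph, and a band $(\alpha,\alpha^{-1})$ would give a nonempty reduced word equal to its inverse.

Write the two bands as $(\alpha,\beta),(\alpha,\gamma)$ and slide. All edges of $\alpha$ are now free, and we zip $(\alpha,\beta)$ from one end to the other. The net effect is to remove this block and leave the other blocks unchanged. In the link graph, vertices of degree two are suppressed. Thus both properties persist, $\tau$ is unchanged, and $b$ drops by one.

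**(c) Neither (a) nor (b) applies.** Then every block has at least three bases. Indeed, a single base would have a free end edge, and two arcs of a tree that contain each other's end edges coincide. Consequently
$$2b=\sum_B|B|\le3\tau.\tag{3}$$
The link graph has a leaf, so some band $(\alpha,\beta)$ has a free edge $e$. Write $\alpha=\alpha_1e\alpha_2$, where both $\alpha_i$ are nonempty. Zip the link at $e$. This increases $b$ by one.

We compute the change in $\tau$ in two stages. First replace $\alpha$ by $\alpha_1,\alpha_2$. Suppose that its block had $d$ bases. The resulting bases fall into two groups, on the two sides of $e$ in $K$, of sizes $d_1+d_2=d+1$. Both sizes are at least two, because the end edges of $\alpha$ are not free. The contribution to $\tau$ therefore falls from $d-2$ to at most
$$(d_1-2)+(d_2-2)=d-3.$$
Next replace $\beta$ by its two remaining parts. This raises $\tau$ by at most one. So $\tau$ does not increase overall.

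Each step removes edges, so the procedure terminates. Only (c) increases $b$, and (3) shows that $b\le6N+1$ throughout. Every zip used identifies distinct edges, so the rank estimates in §2.3 show that $r-b$ never increases. By (2), $r\le7N+1$.

By (1), every shape encountered has $O(N)$ edges. A base crosses each edge at most once, so every shape has size $O(N^2)$. Lemmas 4, 2 and 3 now give the derivation. ∎

**Proof of Theorem B.** Restrict the transition system of §2.2 to the width given by Proposition 5. Label each transition by its map, extended by the identity on all other letters, including $\#$. Take $w_0=t_{u_1}\#\cdots\#t_{u_m}$.

By Lemma 1 and the Hopf property, each accepted composite sends $w_0$ to a word of the stated language. By Proposition 5, every word of that language arises in this way. ∎

Reachability in this finite system already decides Theorem A for $G=F$, and hence solves Problem F39.

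## 4. Epimorphisms

For general $G$ the link graph can have cycles. We choose a minimal solution, bound its periodicity, and zip in a different order.

Suppose that an epimorphism $\varphi$ satisfies the constraints. Write $\widehat D_\varphi=(X,\mathcal R)$, of size $\sigma=O(N^2)$. Let $\gamma_i$ be the image of $t_{u_i}$ in Lemma 4. Consider all diagrams of this shape in which the label of each $\gamma_i$ is accepted by the $i$th automaton. Among them, fix a diagram $D=(\Gamma,\mathcal B)$ with the **fewest edges**.

The graph $\Gamma$ is a subdivision of $X$. We call the edges of $X$ *segments*. Let $\theta:\Gamma\to Z$ be the quotient obtained by zipping all links. The edges of $Z$ are the classes of edges of $\Gamma$ under the equivalence relation generated by links.

Divide each band into *pieces* at every position where either side passes a vertex of $X$. There are at most $\sigma$ pieces, and each side of a piece lies in one segment. The *depth* of a link is the number of links between it and the nearer end of its piece.

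### 4.1. An arithmetic lemma

Inequalities between vectors are coordinatewise. The gcd of a vector is the gcd of its entries.

**Lemma 6.** *There is an absolute constant $C$ with the following property. Let $Mk=c$ be an integer linear system in $d$ unknowns, let $\Lambda:\mathbb Z^d\to\mathbb Z^{d'}$ be affine, and let $Q$ be a positive integer. Suppose that $H\ge2$ bounds $d$, $Q$, and the absolute values of all coefficients and constant terms.*

*Let $k^0\in\mathbb N^d$ be a solution such that $g=\gcd\Lambda(k^0)$ divides $Q$. If the largest entry $T$ of $k^0$ exceeds $H^{Cd^2}$, then there is a nonzero $v\in\mathbb N^d$ with*
$$Mv=0,\qquad 2Qv\le k^0,\qquad\gcd\Lambda(k^0-Qv)=g.$$

*Proof.* Put $\Delta=d!H^d$. By Cramer's rule, the vertices of the polyhedron $\{k\ge0:Mk=c\}$ have entries at most $\Delta$, and its extreme rays have integer generators with entries at most $\Delta$. By Carathéodory's theorem, $k^0$ is a convex combination of vertices plus a nonnegative combination of at most $d$ such generators. Hence, when $T>2\Delta$, there is a nonzero $v_1\in\mathbb N^d$ with
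$$Mv_1=0,\qquad\|v_1\|_\infty\le\Delta,\qquad\frac{T}{2d\Delta}\,v_1\le k^0.\tag{4}$$
Write $\Lambda(k^0-sQv_1)=g(z-sa)$. Here $z,a$ are integer vectors, $\gcd z=1$, and $\|a\|_\infty\le H^{O(d)}$.

If $a=0$, take $v=v_1$.

If $a$ is a nonzero multiple of $z$, then $\|z\|_\infty\le\|a\|_\infty$. Add the equations $\Lambda(k)=\Lambda(k^0)$ to the system. The enlarged system has coefficients and constant terms bounded by $H^{O(d)}$. Applying (4) to it gives the required $v$ once $T>H^{O(d^2)}$.

Otherwise the matrix $(z,a)$ has a nonzero $2\times2$ minor $\delta$, and $|\delta|\le TH^{O(d)}$. A prime dividing all entries of $z-sa$ divides $\delta$. Each prime does so for at most one residue class of $s$, since $\gcd z=1$.

Let $\omega$ be the number of primes dividing $\delta$. By inclusion–exclusion, at least $J2^{-\omega}-2^\omega$ integers in $[1,J]$ avoid all these classes. So $\gcd(z-sa)=1$ for some $1\le s\le4^\omega+1$. Only six primes are smaller than $16$, so $4^\omega\le4^6|\delta|^{1/2}$. Thus $s\le T^{1/2}H^{O(d)}$. By (4), the vector $v=sv_1$ works once $T>H^{O(d)}$. ∎

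### 4.2. Bounding periodicity while preserving surjectivity

**Proposition 7.** *There is a bound $E=2^{(\sigma+\nu)^{O(1)}}$ such that, for every segment $x$, the path $\theta(x)$ contains no $E$th power of a nonempty path.*

*Proof.* Suppose that some $\theta(x)$ contains $w^j$, where $w$ is not a proper power and $j\ge4\sigma+4$. Put $p=|w|$. We bound $j$ in five steps.

**Step 1: cells and runs.** As a word in the edges of $Z$, the path $w$ is cyclically reduced. It is not a proper power, and it is not conjugate to its inverse in the free group on those edges. So the only occurrences of $w^{\pm1}$ in $w^3$ are its three thirds.

A *cell* of a path in $Z$ is the middle third of an occurrence of $w^{\pm3}$. By the preceding remark, distinct cells share no edge position, and adjacent cells have the same sign. A *run* is a maximal sequence of adjacent cells, and its *length* is its number of cells. We orient cells and runs so that they read positive powers of $w$.

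Cells and runs of the paths $\theta(x)$ are called *segment cells* and *segment runs*. We regard them as subpaths of $\Gamma$. There is a segment run $\rho_0$ of length at least $j-2$.

Consider a band, and let $W=\theta(\alpha)=\theta(\beta)$. A cell of $W$ is a segment cell on a given side unless its cube straddles a junction of two segments on that side. In that case call it *extra* for that side. Each junction accounts for at most three extra cells. So there are at most $3\sigma$ extra cells over all bands and sides.

On either side, a run of $W$ is a concatenation of whole segment runs and extra cells, and no two of these segment runs are adjacent. Call the run *plain* if it has no extra cell on either side. It is then a single segment run on each side. The non-plain runs contain at most $9\sigma$ occurrences of segment runs altogether.

**Step 2: lengths and offsets.** Group the segment runs into classes, by identifying the two sides of every plain run. Runs in one class have the same length. Introduce an unknown length $k_{[\rho]}$ for each class $[\rho]$.

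For each non-plain run, impose the linear equation saying that its lengths, computed on the two sides, agree. Each occurrence of a segment run $\rho$ in it has a *position*: the number of cells preceding $\rho$ in that run, computed on its own side. This is an affine function of $k$.

Form a weighted graph whose vertices are the classes. For every pair of occurrences $\rho,\rho'$ in one non-plain run, on either side, add an edge from $[\rho]$ to $[\rho']$ of weight
$$\operatorname{position}(\rho')-\operatorname{position}(\rho).$$
Reversing an edge negates its weight. Let $\Omega$ be the component containing $[\rho_0]$.

Each equation involves only classes in $\Omega$ or only classes outside it. We keep the lengths outside $\Omega$ fixed. This leaves a system $Mk=c$ in $d\le9\sigma+1$ unknowns, solved by the actual lengths $k^0$.

Let $\Lambda(k)$ list the weights of the fundamental cycles of a spanning tree of $\Omega$. The weights of closed walks at any vertex of $\Omega$ form the group $(\gcd\Lambda(k))\mathbb Z$. All coefficients and constant terms of the system and of $\Lambda$ are polynomially bounded in $\sigma$.

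**Step 3: the gcd is small.** We claim that
$$1\le\gcd\Lambda(k^0)\le4\sigma+1.\tag{5}$$
Say that two segment cells are *matched* if they occupy the same place on opposite sides of a band. Let $\kappa$ be the number of classes of the equivalence relation generated by matching.

Suppose that one edge of a link of depth at least $2p$ lies in a segment cell. The cube of that cell then lies within the piece. So the other edge of the link lies at the same position in a matched segment cell. Therefore, under links of depth at least $2p$, the edges in segment cells form at least $p\kappa$ classes.

There are at most $4p\sigma$ other links, and each reduces the number of classes by at most one. Under all links there are at most $p$ classes, because these edges map to edges of $w$. Thus $p\kappa\le p+4p\sigma$, that is, $\kappa\le4\sigma+1$.

Two of the first $4\sigma+2$ cells of $\rho_0$ are therefore joined by a chain of matchings. Suppose that the $i$th cell of $\rho$ is matched with the $i'$th cell of $\rho'$. If the run containing them is plain, then $[\rho]=[\rho']$ and $i=i'$. Otherwise there is an edge from $[\rho]$ to $[\rho']$ of weight $i-i'$ at $k^0$. Summing along the chain gives a closed walk of nonzero weight, at most $4\sigma+1$ in absolute value. This proves (5).

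**Step 4: shortening.** Put $Q=(4\sigma+1+\nu^2)!$. The powers of a $\nu\times\nu$ Boolean matrix $U$ are periodic from exponent $\nu^2$ onwards, with period dividing $\nu!$. Hence $U^Q=U^{2Q}$.

By (5), $g=\gcd\Lambda(k^0)$ divides $Q$. Suppose that $j-2$ exceeds the bound of Lemma 6, which is $2^{(\sigma+\nu)^{O(1)}}$. We obtain a solution $k=k^0-Qv\ne k^0$ with $\gcd\Lambda(k)=g$. Every changed entry is still at least $Q$.

Replace each segment run $\rho$ with $[\rho]\in\Omega$ by $w^{k_{[\rho]}}$. This defines a map $\theta':X\to Z$. Reading labels in $Z$ gives a labelled subdivision $D'$ of $X$ with fewer edges than $D$.

The replacement preserves first letters, last letters and reducedness. It changes each run of a band to the same length on both sides, so $\theta'(\alpha)=\theta'(\beta)$ for all relations. Hence (D1) and (D2) hold. The transition matrix of every oriented segment is unchanged, because $U^Q=U^{2Q}$. So the labels of the $\gamma_i$ are still accepted.

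**Step 5: surjectivity survives.** Let $o_\rho$ be the initial vertex of the replaced run $\rho$ in $D'$.

Suppose that $\rho,\rho'$ occur in one run of a band. From $o_\rho$, travel back along its side to the initial vertex of the band, and then forward to $o_{\rho'}$. The two sides have equal $\theta'$-images. So the image of this path is homotopic to $w^t$, where $t$ is the difference of positions at $k$. For a plain run, $t=0$.

Concatenating such paths realizes every closed walk in $\Omega$. Consequently, if $[\rho]\in\Omega$ and $t\in g\mathbb Z$, there is a loop at $o_\rho$ whose $\theta'$-image is homotopic to $w^t$.

Now take any loop $\gamma$ at $o$ in $X$. Each shortened run has lost a power of $w$ with exponent in $Q\mathbb Z\subseteq g\mathbb Z$. At every traversal of such a run, insert into $\gamma$ a loop that restores the missing power, with the appropriate sign. The resulting loop has $\theta'$-image homotopic to $\theta(\gamma)$. Thus $D'$ satisfies (D3).

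This contradicts the minimality of $D$, and so bounds $j$. ∎

### 4.3. Zipping by depth

A *straight-line program* is an acyclic context-free grammar producing a single word. We use the following known fact; see [17].

> A word of length at most $\lambda$, where $\lambda\ge2$, with at most $\delta j$ distinct factors of each length $j\ge1$ has a straight-line program of size $O(\delta\log^2\lambda)$.

**Proposition 8.** *Zip all links of $D$, one at a time, in order of non-increasing depth. Every diagram encountered has rank $O(\sigma)$. Its shape has $O(\sigma)$ edges and relations, and has size $O(E\sigma^2)$. The sides of its relations have straight-line programs of size polynomial in $\sigma+\log E$.*

*Proof.* Fix a stage, with quotient map $q:\Gamma\to\Gamma'$. In each piece the zipped links form an interval. The unzipped links of the piece form at most two intervals, which we call *stubs*. There are at most $2\sigma$ stubs, and the current bands are concatenations of stubs.

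Only the first zip in a piece can raise the rank. Hence $r,b\le2\sigma$, and by (1) the shape has at most $10\sigma$ edges.

*Lengths.* Let $\ell$ be the largest depth of an unzipped link. Every stub has length at most $2\ell+2$, and every zipped link has depth at least $\ell$.

The *context* of an oriented edge of $\Gamma$ is the $\theta$-image of the subpath of length $2\ell+1$ centred at that edge, provided this subpath lies in its segment. The two edges of a zipped link have contexts, and these are equal. So distinct oriented edges identified by $q$ have equal contexts.

Suppose that one side of a stub crosses an oriented edge of $\Gamma'$ exactly $c\ge2$ times. Two of these crossings are at distance $t\le(2\ell+1)/(c-1)$. Their contexts agree, so some $\theta(x)^{\pm1}$ has a factor with period $t$ and length $2\ell+1+t\ge ct$. Proposition 7 gives $c<E$. Summing over stubs and edges of the shape gives size $O(E\sigma^2)$.

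*Compression.* Call the ends of the two sides of each zipped interval *cuts*. There are at most $4\sigma$ cuts. If a subpath $\eta$ of a segment lies in one side of a zipped interval, we may *transport* it to the other side. This does not change $q(\eta)$.

We claim that if $q(\eta)$ passes through a natural vertex in its interior, then some iterated transport of $\eta$ has a cut in its interior. Suppose that none has. Then each side of a zipped interval that shares an edge with one of these transports contains it entirely. So for an interior vertex $z$ of $\eta$, the fibre $q^{-1}(q(z))$ consists exactly of the corresponding vertices of the transports. Thus $q(z)$ has valence two. Its fibre contains no cut and no vertex of $X$, so it is neither $o$ nor an end of a band. It is therefore not natural, which proves the claim.

Consider a path of $j\ge2$ edges of the current shape that occurs in the $q$-image of a segment. By the claim, it has an occurrence across a cut. It is determined by that cut, the direction of travel, and the index of the shape edge traversed just after the cut. So there are at most $8\sigma j$ such paths. For $j=1$ there are at most $20\sigma$.

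Each base, written in the edges of the shape, is a concatenation of $O(\sigma)$ paths lying in images of stubs and $O(\sigma)$ single edges. Apply the quoted fact with $\delta=20\sigma$. ∎

### 4.4. Proof of Theorem A

By Lemma 1, a successful derivation implies a positive answer.

Conversely, suppose that the answer is positive. Lemma 4 takes $P_0$ to $\widehat D_\varphi=\widehat D$. Proposition 8 and Lemma 2 remove the bands of $D$, and Lemma 3 then reaches $P_A$. The composite sends $t_{u_i}$ to the label of $\gamma_i$ in $D$, so this derivation is successful.

All its graphs and individual maps have polynomial size. Each presentation has polynomially many relations, of at most exponential length, with polynomial-size straight-line programs. This includes the intermediate presentations of Lemma 2, whose relations arise from those of a shape by boundedly many substitutions and extractions of factors.

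Now search the transition system of §2.2 backwards from $(P_A,\mu_A)$. At each step, guess a predecessor and a move within these bounds, verify the move, and replace $\mu$ by $\mu\circ h$. Accept on reaching an initial state. Only two consecutive states are stored.

Verification takes polynomial space:

- Surjectivity of a graph map on fundamental groups is checked by Stallings folding.
- Incidence and equality of compressed paths are checked letter by letter.
- The deletions in Lemma 4 involve presentations of polynomial size, so their certificates can be guessed explicitly.
- Every other deletion removes either an empty relation, or $(\alpha_1e\alpha_2,\beta_1e\beta_2)$ in the presence of $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$. These are equality checks.

By Savitch's theorem, the problem is in PSPACE.

For hardness we use Kozen's theorem [19]: it is PSPACE-hard to decide whether regular languages $R_1,\dots,R_j\subseteq\{a,b\}^*$, given by automata, have a common word. In $F(a,b,c)$, take
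$$u=c^j,\qquad L=cR_1cR_2\cdots cR_j.$$
If $w$ is a common word, the automorphism that fixes $a,b$ and sends $c$ to $cw$ maps $u$ into $L$.

Conversely, suppose that $\varphi(c)^j\in L$. This power is a positive word, so $\varphi(c)$ is cyclically reduced and positive. It begins with $c$ and contains $c$ exactly once. Hence $\varphi(c)=cw$ with $w\in\bigcap_iR_i$. ∎

## 5. Consequences

**Proof of Corollary C.** Questions 1–4 are instances of Theorem A or of its complement.

For 1, constrain $u$, or each generator of $K$, to map into $H$. For 2, take $L=A^*$. For 3, let $L$ be the regular set of cyclically reduced words containing $v$; then $v$ is orbit-blocking exactly when the orbit of $u$ misses $L$. For 4, impose no constraints.

For 5, note that the cyclic length of $g$ is $|g^2|-|g|$. Take the finite system from the proof of Theorem B for the tuple $(u^2,u,v^2,v)$, with every $L_i=F$. Write $[w]$ for the vector counting the occurrences of each oriented edge name in a word $w$. For each state $\xi$, let $V_\xi$ be the rational span of the vectors
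$$[h(t_{u^2})]-[h(t_u)]-[h(t_{v^2})]+[h(t_v)],$$
where $h$ ranges over the maps of paths from an initial state to $\xi$.

Each transition acts linearly on these vectors. So the spaces $V_\xi$ can be computed by propagating the initial vectors along transitions until no dimension increases. The words $u,v$ are translation equivalent exactly when the sum of coordinates vanishes on the space at the final state. ∎

**Constraints up to conjugacy.** In Theorem A, any constraint may be replaced by "some conjugate of $\varphi(u)$ lies in $L$". To see this, ask for an epimorphism $\psi:G*\langle z\rangle\to F*\langle d\rangle$ with
$$\psi(y)\in F\quad(y\in Y),\qquad\psi(z)\in dF,\qquad\psi(zuz^{-1})\in dLd^{-1}.$$
Since $A\cup\{\psi(z)\}$ is a basis of the target, $\psi$ is onto exactly when $\psi(G)=F$.

For example, a link in $S^3$ with meridians $m_1,\dots,m_n$ is a boundary link exactly when its group has an epimorphism onto $F(a_1,\dots,a_n)$ sending each $m_i$ to a conjugate of $a_i$ [15]. Using the Wirtinger presentation, boundary links can therefore be recognized from a link diagram in polynomial space.
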